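\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\BB}{\mathcal B}
\newcommand{\XX}{\mathcal X}
\newcommand{\Tam}{\operatorname{Tam}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\area}{\operatorname{area}}

\begin{document}

\title{Tamagawa Products, Component Groups, and Heegner Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$ of conductor $N$. We prove that the Tamagawa product of $E$ is bounded by a fixed power of $N$, with no hypothesis on the reduction of $E$: it is $O_\varepsilon(N^{37/12+\varepsilon})$. For semistable curves we lower Pasten's exponent $11/2$ to $5/2$. For coprime positive integers $a+b=c$, we show that $abc$ has $O_\varepsilon(\rad(abc)^{5/3+\varepsilon})$ divisors, where the previous exponent was $8/3$.

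There are two main steps. We bound the cokernels on component groups for optimal elliptic quotients of Shimura-curve Jacobians of arbitrary level. We then prove that every nonzero integral differential on a compact Shimura curve $X_0^D(M)$ has Petersson norm $\gg_\varepsilon(DM)^{-1/3-\varepsilon}$.
\end{abstract}

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ with conductor $N$ and minimal discriminant $\Delta$. Put
\[
\Tam(E)=\prod_p\,[E(\Q_p):E^0(\Q_p)],
\qquad
\Pi(E)=\prod_{p\mid N}v_p(\Delta).
\]
We write $\nu(n)$ for the number of prime factors of an integer $n$, and $\tau(n)$ for its number of divisors. The Kodaira--N\'eron classification gives $\Tam(E)\le4^{\nu(N)}\Pi(E)$.

A folklore conjecture predicts that $\Tam(E)\ll_\varepsilon N^\varepsilon$, and de Weger \cite{deWeger} and Hindry \cite{Hindry} observed that this would follow from Szpiro's conjecture. The general bound $\log|\Delta|\ll N\log\log N$ of \cite{PastenSzpiro} controls each factor of $\Pi(E)$ by a power of $N$, but the number of factors is unbounded. One is led to the polynomial form of the conjecture: is $\Tam(E)$ bounded by a fixed power of $N$?

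Pasten \cite{Pasten} proved that $\Pi(E)\ll_\varepsilon N^{11/2+\varepsilon}$ for semistable $E$. He obtained the same bound for $\Tam(E)$ when $E$ has at least two multiplicative primes and its additive primes lie in a fixed finite set, on which the constant then depends. To our knowledge the question has remained open for general $E$. Our first result answers it.

\begin{thm}[Polynomial bound for Tamagawa products]\label{thm:all}
For every elliptic curve $E/\Q$ and every $\varepsilon>0$,
\[
\Pi(E)\ll_\varepsilon N^{37/12+\varepsilon}
\qquad\text{and}\qquad
\Tam(E)\ll_\varepsilon N^{37/12+\varepsilon}.
\]
\end{thm}

The exponent is smaller in the cases treated by Pasten. For $n\ge2$, put
\[
\theta(n)=\frac53\quad\text{if $n$ is even},
\qquad
\theta(n)=\frac53\cdot\frac n{n-1}\quad\text{if $n$ is odd}.
\]

\begin{thm}[Semistable curves]\label{thm:ss}
If $E/\Q$ is semistable with $n\ge2$ bad primes, then $\Pi(E)\ll_\varepsilon N^{\theta(n)+\varepsilon}$, uniformly in $n$. Every semistable $E/\Q$ satisfies $\Pi(E)\ll_\varepsilon N^{5/2+\varepsilon}$.
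\end{thm}

\begin{thm}[Divisors of $abc$]\label{thm:abc}
For coprime positive integers $a,b,c$ with $a+b=c$,
\[
\tau(abc)\ll_\varepsilon\rad(abc)^{5/3+\varepsilon}.
\]
\end{thm}

Theorem~\ref{thm:abc} improves the exponent $8/3$ in the ``$d(abc)$ theorem'' of \cite{Pasten}. We do not prove the conjectured bound $N^\varepsilon$, which remains open.

The overall strategy is Pasten's. For a suitable factorization $N=DM$, one compares the degrees of the parametrizations of the isogeny class of $E$ by $X_0(N)$ and by the Shimura curve $X_0^D(M)$. By work of Ribet and Takahashi \cite{RT,Takahashi}, the ratio of these degrees is $\prod_{p\mid D}v_p(\Delta)$, up to factors coming from isogenies and component groups. It is also, up to the Manin constant and a bounded factor, a ratio of squared Petersson norms. We improve the estimates on both sides of this comparison.

On the algebraic side, the difficulty lies in the cokernels of the maps on component groups at primes dividing $D$. In \cite{Pasten} they are controlled by finiteness theorems for generalized Fermat equations, which require a fixed set of additive primes. Proposition~\ref{prop:degrees} shows, for every $E$, that their orders divide an absolute constant times $\gcd(v_q(\Delta),q-1)$ for \emph{every} multiplicative prime $q$. The proof combines Takahashi's use of definite quaternion algebras with a theorem of Papikian and Rabinoff \cite{PR}, by which the order of such a cokernel divides the number of roots of unity in the local field.

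On the analytic side, one needs to know that integral differentials are not too small. Call a holomorphic differential $\eta$ on $X=X_0^D(M)$ \emph{integral} if it comes from an invariant differential on the N\'eron model over $\Z$ of the Jacobian of $X$. Put $\|\eta\|^2=\frac i2\int_{X(\C)}\eta\wedge\bar\eta$.

\begin{thm}[Norms of integral differentials]\label{thm:norm}
Let $D>1$ be a product of an even number of distinct primes, let $M$ be prime to $D$, and put $N=DM$. Every nonzero integral differential $\eta$ on $X_0^D(M)$ satisfies
\[
\|\eta\|\gg_\varepsilon N^{-1/3-\varepsilon}.
\]
\end{thm}

The earlier bound is $\|\eta\|\gg_\varepsilon N^{-5/6-\varepsilon}M^{-1/2}$ \cite{Pasten}. It comes from one Galois orbit of Heegner points and a comparison of the supremum norm with the Petersson norm. We use about $N$ Heegner points at once, from many quadratic fields. Two such points that are close to each other give a quaternion order whose discriminant is divisible by $N$, and this happens rarely. The points are therefore well spaced on average, and their contributions to $\|\eta\|^2$ can be added.

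Theorem~\ref{thm:all} uses the recent preprint of Chi, Liu and Nie \cite{CLN}, which proves that the Manin constant is $1$. The other three theorems do not depend on it.

Section~2 compares the degrees of the parametrizations. Section~3 bounds the values of an integral differential at Heegner points from below. Section~4 counts close pairs of Heegner points and proves Theorem~\ref{thm:norm}. Section~5 deduces Theorems~\ref{thm:all}--\ref{thm:abc} and ends with a remark on the limits of the method.

\section{Brandt modules and parametrization degrees}

Here we compare the degrees of the Shimura-curve parametrizations of an elliptic curve $E/\Q$ with arbitrary reduction. Let $f=\sum a_nq^n$ be its newform. Let $\PP$ be its set of multiplicative primes, assumed nonempty, and put
\[
e_p=v_p(\Delta)\quad(p\in\PP),
\qquad
G=\gcd\{e_p,\ p-1:\ p\in\PP\}.
\]
For positive rational numbers $a,b$, write $a\sim b$ if $Ca/b$ and $Cb/a$ are integers for some absolute positive integer $C$. We only compose a bounded number of these relations at a time.

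\subsection{Optimal quotients}

Call a subset $S\subseteq\PP$ even or odd according to its cardinality, and put $D_S=\prod_{p\in S}p$. For even $S$, let $X_S=X_0^{D_S}(N/D_S)$ and let $J_S$ be its Jacobian. Thus $X_\emptyset=X_0(N)$. Modularity and the Jacquet--Langlands correspondence give an optimal quotient
\[
\pi:J_S\longrightarrow A_S,
\]
where $A_S$ is an elliptic curve isogenous to $E$ over $\Q$. Define $\delta(S)$ by $\pi\circ\pi^\vee=[\delta(S)]$. This is the degree of the map $X_S\to A_S$ over $\C$ obtained from any Abel--Jacobi embedding.

By Mazur and Kenku \cite{Mazur,Kenku}, $E$ and $A_S$ are joined by an isogeny of degree at most $163$. Writing $e_p(A_S)$ for the valuation of the minimal discriminant of $A_S$, Tate uniformization gives $e_p(A_S)\sim e_p$ for $p\in\PP$.

\begin{prop}\label{prop:degrees}
There is an absolute positive integer $C$ such that the following hold for every even $S\subseteq\PP$.
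\begin{enumerate}
\item[(i)] For $p\in S$, the order of the cokernel of the map $\Phi_p(J_S)\to\Phi_p(A_S)$ on geometric component groups divides $CG$.
\item[(ii)] One has $\displaystyle\delta(S)\prod_{p\in S}e_p\le(CG)^{|S|}\,\delta(\emptyset)$.
\end{enumerate}
\end{prop}

\subsection{The saturation index}

For odd $T\subseteq\PP$, choose an Eichler order of level $N/D_T$ in the definite quaternion algebra of discriminant $D_T$. Let $\BB(T)$ be its Brandt module, the free abelian group on its right ideal classes. The classes form an orthogonal basis for a pairing in which $\langle[I],[I]\rangle$ is half the number of units in the left order of $I$. This integer divides $12$. For a prime $r\nmid N$, the Hecke operator $T_r$ is self-adjoint and multiplies degrees by $r+1$.

Since $f$ is new, the vectors on which every $T_r$ acts by $a_r$ form a saturated sublattice of rank one. Let $g_T$ generate it, and put $\xi(T)=\langle g_T,g_T\rangle$.

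Now let $S$ be even and $p\in\PP$. Put $T=S\cup\{p\}$ if $p\notin S$, and $T=S\setminus\{p\}$ if $p\in S$. The variety $J_S$ is semistable at $p$. Let $\Lambda$ be the geometric character group of the toric part of its reduction. We use the following standard description \cite{Ribet90,Buzzard,BC}; see also \cite{Kohel,Takahashi}.
\begin{itemize}
\item If $p\notin S$, then $\Lambda$ is the degree-zero part of $\BB(T)$.
\item If $p\in S$, then $\Lambda$ is the kernel in $\BB(T)$ of the two degeneracy maps removing $p$ from the level.
\end{itemize}
These identifications respect the $T_r$ and carry the monodromy pairing to $\langle\ ,\ \rangle$. In both cases $\Lambda$ contains $g_T$.

Identify the character group of $A_S$ with $\Z$. Its monodromy pairing is multiplication by $e_p(A_S)$. The maps $\pi$ and $\pi^\vee$ induce $\pi^*:\Z\to\Lambda$ and $\pi_*:\Lambda\to\Z$, with
\begin{equation}\label{eq:adjoint}
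\pi_*\pi^*=\delta(S),
\qquad
\langle\pi^*(1),x\rangle=e_p(A_S)\,\pi_*(x)\quad(x\in\Lambda).
\end{equation}
The map $\pi_*$ is surjective because $\pi^\vee$ is a closed immersion \cite{CS}. Define a positive integer $s_p(S)$ by
\[
\pi^*(1)=\pm s_p(S)\,g_T .
\]
By Grothendieck's description of component groups, $s_p(S)$ is the order of the cokernel of $\Phi_p(J_S)\to\Phi_p(A_S)$ \cite{RT,CS}.

Parts (i) and (ii) of the next lemma go back to \cite{Ribet90,RT,Takahashi}, and part (iii) is a case of \cite[Corollary~3.17]{PR}. We include the proofs to show that no condition on $N$ is needed.

\begin{lem}\label{lem:index}
Write $s=s_p(S)$ and $e=e_p(A_S)$.
\begin{enumerate}
\item[(i)] We have $\delta(S)\,e=s^2\xi(T)$ and $s\mid e$.
\item[(ii)] If $p\notin S$, then $s\sim e$.
\item[(iii)] If $p\in S$, then $s\mid2(p-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take $x=\pi^*(1)$ in \eqref{eq:adjoint} to get the formula. Since $\pi_*$ is surjective, \eqref{eq:adjoint} also gives $s\langle g_T,\Lambda\rangle=e\Z$. Hence $s\mid e$.

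(ii) For $x\in\BB(T)$ and a prime $r\nmid N$, the vector $(r+1-T_r)x$ has degree zero, so it lies in $\Lambda$. Thus $e/s$ divides $(r+1-a_r)\langle g_T,x\rangle$. As $g_T$ is primitive, $\langle g_T,\BB(T)\rangle$ contains $12\Z$. Therefore $e/s$ divides $12m$, where $m=\gcd_{r\nmid N}\#E(\F_r)$. By Katz \cite{Katz}, $m$ divides the order of the rational torsion subgroup of a curve isogenous to $E$. Mazur's theorem \cite{Mazur} gives $m\le16$.

(iii) By the theorem of \v Cerednik and Drinfeld \cite{BC}, the unramified quadratic twist of $(J_S)_{\Q_p}$ by the Atkin--Lehner involution $w_p$ has split purely toric reduction. The involution acts on $A_S$ by a sign. We may thus twist $\pi$, which does not change the maps on geometric character groups.

After twisting, we have uniformizations $\mathcal T/\Lambda$ and $\mathbb G_m/q^{\Z}$ of the two varieties over $\Q_p$, with $\mathcal T$ a split torus. The map $\pi^\vee$ lifts to a closed immersion $\iota:\mathbb G_m\to\mathcal T$ with $\iota(q)=g^s$, where $g\in\Lambda\subset\mathcal T(\Q_p)$ corresponds to $\pm g_T$. Let $k\mid s$ be the order of $g$ in $(\mathcal T/\iota\mathbb G_m)(\Q_p)$, and write $g^k=\iota(u)$. Since $\pi^\vee$ is injective, $u\in q^{\Z}$. Hence $g^k$ is a power of $g^s$, and $k=s$. The quotient torus is split, so $\Q_p$ contains a root of unity of order $s$.
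\end{proof}

\subsection{Exchanging primes}

\begin{proof}[Proof of Proposition~\ref{prop:degrees}]
For $S\subseteq\PP$, define
\[
\Theta(S)=\delta(S)\prod_{p\in S}e_p\quad(S\text{ even}),
\qquad
\Theta(S)=\xi(S)\prod_{p\in S}e_p\quad(S\text{ odd}).
\]
For even $S$, parts (i) and (ii) of Lemma~\ref{lem:index} give
\begin{align}
\Theta(S)&\sim\Theta(S\cup\{q\})&&(q\in\PP\setminus S),\label{eq:up}\\
\Theta(S)&\sim s_p(S)^2\,\Theta(S\setminus\{p\})&&(p\in S).\label{eq:down}
\end{align}

Fix an even $S$, a prime $p\in S$ and any $q\in\PP$. We claim that there is an even set $S'$ containing $q$ with $s_p(S)\sim s_q(S')$. This is clear if $q=p$.

If $q\in S\setminus\{p\}$, take $S'=S$. By \eqref{eq:up},
\[
\Theta(S\setminus\{p\})\sim\Theta(S\setminus\{p,q\})\sim\Theta(S\setminus\{q\}),
\]
and the claim follows from \eqref{eq:down}.

If $q\notin S$, take $S'=(S\setminus\{p\})\cup\{q\}$. Then $\Theta(S)\sim\Theta(S\cup\{q\})\sim\Theta(S')$ by \eqref{eq:up}. Since $S\setminus\{p\}=S'\setminus\{q\}$, the claim again follows from \eqref{eq:down}.

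By Lemma~\ref{lem:index}, $s_q(S')$ divides both $e_q(A_{S'})$ and $2(q-1)$. Hence $s_p(S)$ divides $C\gcd(e_q,q-1)$ for an absolute $C$. This holds for all $q\in\PP$, which proves (i).

For distinct $p,q\in S$, the relations \eqref{eq:up} and \eqref{eq:down} now give $\Theta(S)\le(CG)^2\,\Theta(S\setminus\{p,q\})$, after enlarging $C$. Part (ii) follows by induction on $|S|$.
\end{proof}

\section{Integral differentials at Heegner points}

We next bound the geometric mean of an integral differential over a Galois orbit of Heegner points. In Sections~3 and~4, the integers $D,M,N$ and the differential $\eta$ on $X=X_0^D(M)$ are as in Theorem~\ref{thm:norm}.

Let $B$ be the quaternion algebra of discriminant $D$. Let $\mathcal O_B$ be a maximal order, and $R\subseteq\mathcal O_B$ an Eichler order of level $M$. Write $R^1$ for its group of elements of reduced norm one, and put $\Gamma=R^1/\{\pm1\}$. Then $X(\C)=\Gamma\backslash\HH$. On $\HH$, write $\eta=F(z)\,dz$ and
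\[
u(z)=(\operatorname{Im}z)^2|F(z)|^2 .
\]
The function $u$ is $\Gamma$-invariant, and $\|\eta\|^2=\int_{\Gamma\backslash\HH}u\,d\mu$ for the hyperbolic measure $\mu$.

\subsection{Integral models}

Let $\XX$ be the moduli stack over $\Z$ of abelian surfaces with an $\mathcal O_B$-action satisfying the determinant condition. It is proper, regular and semistable. Give its relative dualizing sheaf $\omega$ the metric $\|dz\|=2\operatorname{Im}z$. Give the determinant $\lambda$ of its Hodge bundle the Faltings metric.

By \cite[Theorem~1.1]{Yuan}, the Kodaira--Spencer map induces an isometric injection $\lambda^{\otimes2}\to\omega^{\otimes2}$ with image $D\omega^{\otimes2}$. So if $L$ is a number field and $P\in\XX(\mathcal O_L)$ corresponds to the surface $A$, then
\begin{equation}\label{eq:KS}
\frac{\widehat{\deg}\,P^*\omega}{[L:\Q]}=h_F(A)+\frac12\log D,
\end{equation}
where $h_F$ is the stable Faltings height.

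The curve $X$ is the coarse moduli space over $\Q$ of pairs $(A,H)$, where $H\subseteq A[M]$ is an $\mathcal O_B$-stable subgroup geometrically isomorphic to $(\Z/M\Z)^2$. Over $\Z[1/M]$ these pairs form a stack $\XX_0(M)$, finite \'etale over $\XX[1/M]$. For a prime $p$, put $W=W(\overline\F_p)$.

\begin{lem}\label{lem:integral}
\begin{enumerate}
\item[(i)] The differential $\eta$ extends to a section of the pullback of $\omega$ to $\XX_0(M)$.
\item[(ii)] For every $p$ and every morphism $\sigma:\operatorname{Spec}W[[t]][1/p]\to X$, the contraction of $\sigma^*\eta$ with $\partial/\partial t$ lies in $W[[t]]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal J$ be the N\'eron model of the Jacobian of $X$.

(i) Let $p\nmid M$, and let $U$ be a scheme \'etale over $\XX_0(M)_W$ with nonempty special fiber. Its smooth locus has a $W$-point, which gives an Abel--Jacobi map over $W[1/p]$. By the N\'eron mapping property, this extends to $U^{\mathrm{sm}}\to\mathcal J_W$. Thus $\eta$ is regular on $U^{\mathrm{sm}}$. The complement has codimension two in the regular scheme $U$, so $\eta$ extends over $U$.

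(ii) Use the point $t=0$ to define an Abel--Jacobi map. The discrete valuation ring $V=W[[t]]_{(p)}$ has uniformizer $p$, and its residue field is separable over $\F_p$. N\'eron models commute with such extensions \cite[\S7.2]{BLR}, so $\sigma$ gives a point of $\mathcal J(V)$. The derivation $\partial/\partial t$ preserves $V$. Hence the contraction lies in $V\cap W[[t]][1/p]=W[[t]]$.
\end{proof}

\subsection{The height inequality}

Call a squarefree integer $d>3$ with $d\equiv3\pmod4$ \emph{admissible} if, in $K=\Q(\sqrt{-d})$, every prime dividing $D$ is inert and every prime dividing $M$ splits. Let $\chi_d$ be the quadratic character of $K$ and $h(-d)$ its class number.

For admissible $d$, let $Z_d\subset X(\overline\Q)$ be the set of pairs $(A,A[\mathfrak M])$, where $\operatorname{End}_{\mathcal O_B}(A)\cong\mathcal O_K$ and $\mathfrak M$ is an ideal with $\mathcal O_K/\mathfrak M\cong\Z/M\Z$. This set is finite and Galois-stable. It is nonempty by Eichler's embedding theorem \cite[Chapter~30]{Voight}. The class group acts freely on the surfaces that occur, so
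\begin{equation}\label{eq:size}
|Z_d|\ge h(-d).
\end{equation}
A point of $\HH$ above $Z_d$ is the fixed point of an embedding $\mathcal O_K\to R$. Its stabilizer in $\Gamma$ is trivial, since $\mathcal O_K^\times=\{\pm1\}$.

For $M=1$ the height that enters the next proposition is computed in \cite{YZ}. An extension to general $M$ is used in \cite{Pasten}. We give a direct argument with the dependence on $M$ that we need.

\begin{prop}\label{prop:height}
Let $\Omega\subseteq Z_d$ be a Galois orbit on which $\eta$ does not vanish. Then, with an absolute implied constant,
\[
\frac1{|\Omega|}\sum_{P\in\Omega}\log u(P)\ge-\log(Nd)-2\frac{L'}{L}(1,\chi_d)-O(1).
\]
\end{prop}

\begin{proof}
Take $P=(A,H)\in\Omega$ with $H=A[\mathfrak M]$. Choose a number field $L$ over which $A$ and its endomorphisms are defined and $A$ has good reduction everywhere. The field $K$ commutes with $B$, so it acts on $\operatorname{Lie}A$ by scalars. We use this action to embed $K$ in $L$. Let $\mathcal L$ be the pullback of $\omega$ to $\operatorname{Spec}\mathcal O_L$. The value $\eta(P)$ is a nonzero element of $\mathcal L\otimes L$.

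\emph{The degree of $\mathcal L$.}
The module $H_1(A(\C),\Z)$ is a sum of two invertible $\mathcal O_K$-modules. So $A$ is geometrically a product of two elliptic curves with complex multiplication by $\mathcal O_K$. By the Chowla--Selberg formula (see \cite{Colmez}), each has Faltings height $\frac14\log d+\frac12\frac{L'}L(1,\chi_d)+O(1)$. Thus \eqref{eq:KS} gives
\begin{equation}\label{eq:degL}
\frac{\widehat{\deg}\,\mathcal L}{[L:\Q]}=\frac12\log(Dd)+\frac{L'}{L}(1,\chi_d)+O(1).
\end{equation}

\emph{The denominator of $\eta(P)$.}
By Lemma~\ref{lem:integral}(i), $\eta(P)$ is integral at all places prime to $M$. Let $p^k\parallel M$, let $\mathfrak p^k$ be the $p$-part of $\mathfrak M$, and let $v\mid p$ be a place of $L$. The reduction of $A$ at $v$ is ordinary. The action on the Lie algebra shows that $H_p=A[\mathfrak p^k]$ is connected if $v\mid\mathfrak p$, and \'etale if $v\mid\bar{\mathfrak p}$.

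The $p$-divisible group of $A$ is the square of an ordinary group of height two. By Serre--Tate theory \cite{KatzST}, the deformation ring of the reduction, with its $\mathcal O_B$-action, is $W[[t]]$, where $1+t$ is the Serre--Tate parameter. The form $dt$ generates $\mathcal L$ at $v$. The prime-to-$p$ part of $H$ extends uniquely over the deformation space.

If $v\mid\mathfrak p$, the connected part of the $p^k$-torsion of the universal deformation extends $H_p$. This gives a morphism $\operatorname{Spec}W[[t]][1/p]\to X$ through $P$. By Lemma~\ref{lem:integral}(ii), $\eta(P)$ is integral at $v$.

If $v\mid\bar{\mathfrak p}$, let $\mathcal A'$ be the universal deformation of the reduction of $A/H_p$, with Serre--Tate parameter $1+t'$. Let $\mathcal K$ be the connected part of $\mathcal A'[p^k]$. The family
\[
\bigl(\mathcal A'/\mathcal K,\ \mathcal A'[p^k]/\mathcal K\bigr),
\]
with the prime-to-$p$ level structure, gives a morphism $\operatorname{Spec}W[[t']][1/p]\to X$ through $P$. For compatible choices of parameters, $1+t=(1+t')^{p^k}$. So $dt$ is $p^k\,dt'$ times a unit. By Lemma~\ref{lem:integral}(ii), $p^k\eta(P)$ is integral at $v$.

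\emph{The product formula.}
We have shown that $\eta(P)\in\overline{\mathfrak M}^{\,-1}\mathcal L$. The ideal $\overline{\mathfrak M}\mathcal O_L$ has norm $M^{[L:\Q]/2}$. Therefore
\[
\frac1{[L:\Q]}\sum_{\sigma:L\to\C}\log\|\eta(P)\|_\sigma
\ge-\frac{\widehat{\deg}\,\mathcal L}{[L:\Q]}-\frac12\log M .
\]
The points $P^\sigma$ cover $\Omega$ with constant multiplicity, and $\|\eta(P)\|_\sigma^2=4u(P^\sigma)$. The result follows from \eqref{eq:degL}.
\end{proof}

\section{Spacing of Heegner points and Petersson norms}

We now prove Theorem~\ref{thm:norm}. Fix $0<\kappa<1/10$ and put
\[
Y=N^{2/3+\kappa}.
\]
The notation $o(1)$ refers to $N\to\infty$ with $\kappa$ fixed, and is uniform in all other data.

\subsection{The choice of discriminants}

Let $\mathcal D$ be the set of admissible $d\in(Y/2,Y]$ for which $L(s,\chi_d)$ has no zero in the disc $|s-1|\le1/10$. As in \cite{Pasten}, a sieve and a zero-density estimate show that there are many of them.

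\begin{lem}\label{lem:disc}
We have $|\mathcal D|\ge YN^{-o(1)}$. For $d\in\mathcal D$,
\[
h(-d)\ge Y^{1/2}N^{-o(1)},
\qquad
\frac{L'}{L}(1,\chi_d)\le o(1)\log N .
\]
\end{lem}

\begin{proof}
Let $k$ be $8$ times the product of the odd primes dividing $N$. Require $d\equiv7\pmod8$ if $M$ is even, and $d\equiv3\pmod8$ otherwise. Together with the splitting conditions, this places $d$ in a coset of a subgroup of $(\Z/k\Z)^\times$ of index at most $2^{\nu(N)+2}$.

Detect the coset by characters $\psi$ modulo $k$. For nonprincipal $\psi$ and $y\le Y$, M\"obius inversion and the P\'olya--Vinogradov inequality give
\[
\sum_{\substack{d\le y\\ d\text{ squarefree}}}\psi(d)
\ll\sum_{m\ge1}\min\Bigl(\frac Y{m^2},\,k^{1/2}\log k\Bigr)
\ll Y^{1/2}k^{1/4}\log k\le YN^{-1/12+o(1)}.
\]
For the principal character the sum is $\alpha y+O(2^{\nu(k)}Y^{1/2})$, with $\alpha\gg\varphi(k)/k$. Hence at least $YN^{-o(1)}$ integers in $(Y/2,Y]$ are admissible.

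By \cite[Theorem~12.2]{Montgomery}, only $O(Y^{4/9}\log^{14}Y)$ primitive characters of conductor at most $Y$ have an $L$-function with a zero in $\operatorname{Re}s\ge9/10$, $|\operatorname{Im}s|\le2$. This proves the first assertion.

For $d\in\mathcal D$ there is no exceptional zero, so $L(1,\chi_d)\gg1/\log d$ \cite[Theorem~11.4]{MV}. The class number formula gives the bound for $h(-d)$.

Finally, the Hadamard factorization gives, for $1\le x\le2$,
\begin{equation}\label{eq:hadamard}
\frac{L'}{L}(x,\chi_d)+\frac12\log d=\sum_\rho\operatorname{Re}\frac1{x-\rho}+O(1),
\end{equation}
where $\rho$ runs over the nontrivial zeros. Let $0<\beta<1$. Since $|1-\rho|\ge1/10$, we have $|1+\beta-\rho|\le(1+10\beta)|1-\rho|$, and so
\[
\operatorname{Re}\frac1{1-\rho}\le(1+10\beta)^2\operatorname{Re}\frac1{1+\beta-\rho}.
\]
Apply \eqref{eq:hadamard} at $x=1$ and at $x=1+\beta$, where $L'/L$ is $O(1/\beta)$. We get $\frac{L'}L(1,\chi_d)\le O(\beta\log d+1/\beta)$. Take $\beta=(\log d)^{-1/2}$.
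\end{proof}

\subsection{Close pairs}

Let $Z$ be the disjoint union of the $Z_d$ for $d\in\mathcal D$, and let $\widetilde Z$ be its preimage in $\HH$. Let $\varrho$ denote hyperbolic distance. For $z\in\widetilde Z$, put
\[
m(z)=\#\{w\in\widetilde Z:\varrho(z,w)\le2\}.
\]
This depends only on the image of $z$ in $Z$.

The next estimate is a form of Linnik's basic lemma (see \cite{EMV}) that is uniform in the quaternion order. The congruence in its proof is familiar from the work of Gross and Zagier on singular moduli \cite{GZ}.

\begin{prop}\label{prop:pairs}
We have $\sum_{P\in Z}m(P)\le|Z|+Y^3N^{-1+o(1)}$.
\end{prop}

\begin{proof}
The group $\Gamma$ acts freely on $\widetilde Z$. So we must count the $\Gamma$-orbits of ordered pairs $(z_1,z_2)$ of distinct points of $\widetilde Z$ at distance at most $2$.

\emph{The invariants of a pair.}
Let $z_i$ lie above $Z_{d_i}$. Let $x_i\in R$ be the element acting on the column vector $(z_i,1)$ as multiplication by $\sqrt{-d_i}$, taken with positive imaginary part. Then $x_i$ determines $z_i$, and $y_i=(1+x_i)/2$ lies in $R$. We have
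\begin{equation}\label{eq:relations}
x_1^2=-d_1,\qquad x_2^2=-d_2,\qquad x_1x_2+x_2x_1=-2t,
\end{equation}
where
\[
t=1-2\operatorname{trd}(y_1y_2)=\sqrt{d_1d_2}\,\cosh\varrho(z_1,z_2).
\]
So $t$ is an integer with $\sqrt{d_1d_2}<t<4Y$.

The elements $1,y_1,y_2,y_1y_2$ span an order of reduced discriminant
\[
|\operatorname{nrd}(y_1y_2-y_2y_1)|=\frac{t^2-d_1d_2}4 .
\]
This order lies in $R$, whose reduced discriminant is $N$. Hence
\[
t^2-d_1d_2=4Nn\qquad\text{for an integer }1\le n\le4Y^2/N .
\]
The pair $(t,n)$ determines $d_1d_2$. By the divisor bound, at most $Y^3N^{-1+o(1)}$ triples $(d_1,d_2,t)$ occur.

\emph{Pairs with given invariants.}
It remains to show that each triple arises from at most $N^{o(1)}$ orbits. Fix one pair $(x_1,x_2)$ with these invariants, and let $\mathcal O$ be the order above. By \eqref{eq:relations} and the Skolem--Noether theorem, any other such pair is $(bx_1b^{-1},bx_2b^{-1})$ for some $b\in B^\times$.

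Then $b^{-1}Rb$ is an Eichler order of level $M$ containing $\mathcal O$. It determines $b$ up to left multiplication by the normalizer of $R$. The group $\Q^\times R^1$ has index at most $2^{\nu(N)+1}$ in this normalizer. So it suffices to show that at most $\tau(Nn)^2$ Eichler orders of level $M$ contain $\mathcal O$.

This is a local question. For $p\mid D$ there is one choice. For $p\nmid D$, the maximal orders containing $\mathcal O\otimes\Z_p$ form a subtree of the Bruhat--Tits tree. They all contain $\Z_p[y_1]$, which is the maximal order of a quadratic \'etale algebra. The maximal orders containing $\Z_p[y_1]$ form a vertex, an edge or an apartment, according as that algebra is an unramified field, a ramified field or split.

Our subtree is therefore a segment, say of length $l$. Its endpoints intersect in an Eichler order of level $p^l$ containing $\mathcal O\otimes\Z_p$, so $l\le v_p(Nn)$. A local Eichler order is an intersection of two maximal orders. Hence there are at most $(v_p(Nn)+1)^2$ choices at $p$, as required.
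\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
The integral differentials on each curve form a lattice, so we may assume that $N$ is large. By \eqref{eq:size} and Lemma~\ref{lem:disc},
\begin{equation}\label{eq:Z}
|Z|\ge Y^{3/2}N^{-o(1)}=N^{1+3\kappa/2-o(1)}.
\end{equation}
The number of zeros of $\eta$ is at most
\[
2\operatorname{genus}(X)-2\le\frac{\mu(\Gamma\backslash\HH)}{2\pi}
=\frac{\varphi(D)M}6\prod_{p\mid M}\Bigl(1+\frac1p\Bigr)\le N^{1+o(1)}.
\]
So the set $Z'$ of points of $Z$ at which $\eta$ does not vanish has at least $|Z|/2$ elements. It is Galois-stable, since $\eta$ is defined over $\Q$. By Proposition~\ref{prop:height} and Lemma~\ref{lem:disc},
\begin{equation}\label{eq:lower}
\Bigl(\prod_{P\in Z'}u(P)\Bigr)^{1/|Z'|}\ge Y^{-1}N^{-1-o(1)}.
\end{equation}

We now bound the same mean from above. The hyperbolic disc of radius $1$ about $z$ contains the Euclidean disc of radius $\frac12\operatorname{Im}z$ about $z$. The mean value inequality for $|F|^2$ gives $u(z)\ll\int_{\varrho(z,w)\le1}u(w)\,d\mu(w)$. Unfolding, we obtain
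\[
\sum_{P\in Z}\frac{u(P)}{m(P)}
\ll\int_{\Gamma\backslash\HH}u(w)\sum_{\substack{z\in\widetilde Z\\ \varrho(z,w)\le1}}\frac1{m(z)}\,d\mu(w).
\]
Any two points in the inner sum are at distance at most $2$. So each $m(z)$ is at least the number of terms, and the inner sum is at most $1$. Thus
\[
\sum_{P\in Z}\frac{u(P)}{m(P)}\ll\|\eta\|^2 .
\]
By Proposition~\ref{prop:pairs} and \eqref{eq:Z}, we also have $\sum_{P\in Z}m(P)\le|Z|^2N^{-1+o(1)}$. Apply the inequality of arithmetic and geometric means to $u/m$ and to $m$:
\[
\Bigl(\prod_{P\in Z'}u(P)\Bigr)^{1/|Z'|}
\le\frac1{|Z'|^2}\sum_{P\in Z}\frac{u(P)}{m(P)}\sum_{P\in Z}m(P)
\le\|\eta\|^2N^{-1+o(1)}.
\]
Comparison with \eqref{eq:lower} gives $\|\eta\|^2\ge N^{-2/3-\kappa-o(1)}$. Since $\kappa$ can be arbitrarily small, the theorem follows.
\end{proof}

\section{Tamagawa products and $abc$ triples}

We return to the notation of Section~2 and combine the two estimates. Let $c_E$ be the Manin constant of the isogeny class of $E$. It is the positive integer for which a N\'eron differential of $A_\emptyset$ pulls back to $\pm2\pi i\,c_Ef(z)\,dz$. We use three facts about it:
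\begin{itemize}
\item $c_E=1$ if $E$ is semistable \cite{Cesnavicius};
\item $c_E$ is bounded by an absolute constant if $E$ is semistable away from $2$ \cite{Pasten};
\item $c_E=1$ for every $E$ \cite[Theorem~1.1]{CLN}.
\end{itemize}

\begin{prop}\label{prop:main}
If $E$ has $n\ge2$ multiplicative primes, then
\[
\prod_{p\in\PP}e_p\ll_\varepsilon c_E^3\,G^n\,N^{\theta(n)+\varepsilon}.
\]
\end{prop}

\begin{proof}
For an elliptic curve $A/\Q$, let $\area(A)$ be the covolume of the period lattice of a N\'eron differential. An isogeny of degree $k$ multiplies N\'eron differentials by a divisor of $k$, so it changes the area by a factor between $1/k$ and $k$. Hence $\area(A_S)\asymp\area(A_\emptyset)$ for every even $S$.

Let $\eta_S$ be the pullback to $X_S$ of a N\'eron differential of $A_S$. It is nonzero and integral, and
\[
\|\eta_S\|^2=\delta(S)\area(A_S).
\]
The standard bound for the Petersson norm of a normalized newform \cite{MaiMurty} gives $\|\eta_\emptyset\|^2\ll_\varepsilon c_E^2N^{1+\varepsilon}$. For nonempty even $S$, Theorem~\ref{thm:norm} gives $\|\eta_S\|^2\gg_\varepsilon N^{-2/3-\varepsilon}$. Since $C^{\nu(N)}\ll_\varepsilon N^\varepsilon$, Proposition~\ref{prop:degrees}(ii) yields
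\begin{equation}\label{eq:even}
\prod_{p\in S}e_p\le(CG)^{|S|}\frac{\delta(\emptyset)}{\delta(S)}
\ll_\varepsilon c_E^2\,G^{|S|}N^{5/3+\varepsilon}.
\end{equation}

If $n$ is even, take $S=\PP$. If $n$ is odd, form $S$ by removing a prime with the smallest $e_p$. Then $\prod_{p\in\PP}e_p\le\bigl(\prod_{p\in S}e_p\bigr)^{n/(n-1)}$, and $n/(n-1)\le3/2$. In both cases the result follows from \eqref{eq:even}.
\end{proof}

\subsection{Elliptic curves}

\begin{proof}[Proof of Theorem~\ref{thm:ss}]
Mestre and Oesterl\'e \cite{MO} proved that if $E$ is semistable and $|\Delta|$ is an $m$-th power, then $m\le5$. Thus $G\le5$, and $\Pi(E)\le5$ when $N$ is prime. For $n\ge2$, apply Proposition~\ref{prop:main} with $c_E=1$, and note that $\theta(n)\le5/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
We first show that
\begin{equation}\label{eq:mult}
\prod_{p\in\PP}e_p\ll_\varepsilon N^{37/12+\varepsilon}.
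\end{equation}
Let $n=|\PP|$. Murty and Pasten \cite{MP} proved that $\log|\Delta|\ll N\log N$. So for $n\le3$ the product is $O_\varepsilon(N^{3+\varepsilon})$. For $n\ge4$ we have $\theta(n)\le25/12$. Moreover, $G$ divides $p-1$ for every $p\in\PP$, so $G^n\le N$. Proposition~\ref{prop:main}, with $c_E=1$, gives \eqref{eq:mult}.

We now include the additive primes. Let $c_4,c_6$ be the invariants of a minimal model, and let $j=c_4^3/\Delta$. For every $p$,
\[
\min\bigl(3v_p(c_4),\,2v_p(c_6)\bigr)<24 .
\]
Otherwise $y^2=x^3-27p^{-8}c_4x-54p^{-12}c_6$ would be an integral model of $E$ with discriminant $6^{12}p^{-24}\Delta$, contradicting minimality. Since $j-1728=c_6^2/\Delta$, it follows that $v_p(\Delta)\le24+\max(0,-v_p(j))$. Hence
\[
\Pi(E)\le25^{\nu(N)}\prod_{v_p(j)<0}\bigl(-v_p(j)\bigr).
\]

At an additive prime $p$ with $v_p(j)<0$, the curve $E$ is a ramified quadratic twist of a Tate curve. Choose a quadratic Dirichlet character of $p$-power conductor that agrees with the twisting character on inertia. Let $E'$ be the twist of $E$ by the product of these characters. Its conductor divides $N$. Its multiplicative primes are the primes with $v_p(j)<0$, and there its minimal discriminant has valuation $-v_p(j)$. Applying \eqref{eq:mult} to $E'$ gives the bound for $\Pi(E)$, and hence for $\Tam(E)$.
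\end{proof}

\subsection{The number of divisors of $abc$}

\begin{proof}[Proof of Theorem~\ref{thm:abc}]
We may assume that $(a,b,c)\ne(1,1,2)$. Put $r=\rad(abc)$. Let $E$ be the Frey curve $y^2=x(x-a')(x+b')$, where $a'+b'+c'=0$ is a signed permutation of the triple with $a'\equiv-1\pmod4$ and $b'$ even.

The reduction of $E$ is described in \cite{DK}. It is semistable away from $2$, and $N\ll r$. Its odd multiplicative primes are the odd primes $p\mid abc$, with $e_p=2v_p(abc)$. If $32\mid abc$, then $2$ is multiplicative too, with $e_2=2v_2(abc)-8$. Therefore
\begin{equation}\label{eq:tau}
\tau(abc)\ll\prod_{p\in\PP}e_p .
\end{equation}

\emph{The integer $G$ divides $4$.}
Suppose not. Then some $k$, either an odd prime or $4$, divides $v_p(abc)$ for every odd $p$. The triple gives an equation
\[
x^k\pm y^k=2^lz^k
\]
with $x,y$ odd, coprime, positive and distinct. For an odd prime $k$, this is impossible by the theorems of Wiles \cite{Wiles} ($l\equiv0\bmod k$), Darmon and Merel \cite{DM} ($l\equiv1\bmod k$) and Ribet \cite{Ribet97} (all other $l$). For $k=4$, the right side is a square or twice a square, which the classical descents of Fermat and Euler exclude.

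\emph{Triples with many prime factors.}
Both $G$ and $c_E$ are now bounded, and $\theta(n)\to5/3$. So \eqref{eq:tau} and Proposition~\ref{prop:main} prove the theorem when $\nu(abc)$ exceeds some $n_0=n_0(\varepsilon)$.

\emph{Triples with few prime factors.}
For $\nu(abc)\le n_0$ we use $p$-adic linear forms in logarithms, as Pasten does. Yu's theorem \cite{Yu} implies the following. For distinct primes $p,q_1,\dots,q_m$ and integers $b_i$ not all zero,
\[
v_p\bigl(q_1^{b_1}\cdots q_m^{b_m}-1\bigr)\ll_m p\,\log\bigl(3+\max_i|b_i|\bigr)\prod_{i=1}^m\log q_i .
\]
Let $p$ divide one of $a,b,c$, and let $x\ne1$ be the ratio of the other two. Then $v_p(abc)\le v_p(x^2-1)$. By \cite{MP} applied to $E$, the exponents in the factorization of $x^2$ are $O(r\log r)$. Hence $v_p(abc)+1\ll_{n_0}p\,(\log r)^{n_0}$. Multiplying over $p\mid abc$ gives $\tau(abc)\ll_\varepsilon r^{1+\varepsilon}$.
\end{proof}

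\begin{rem}[Limits of the method]
The factor $G^n$ in Proposition~\ref{prop:main} comes only from the cokernels in Proposition~\ref{prop:degrees}(i). An absolute bound for these cokernels would give the exponent $5/2$ for all elliptic curves over $\Q$. In the exponent $5/3=1+2/3$, the term $2/3$ is the cost of taking more Heegner points than $\eta$ has zeros. The term $1$ comes from $\log N$ in Proposition~\ref{prop:height}, which is present for every discriminant. A better nonvanishing theorem alone would therefore not take this argument below the exponent $1$.
\end{rem}

\end{document}
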